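# Large mapping tori: free products, hyperbolic groups and deficiency one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Button proved that an ascending HNN extension of a finitely generated non-abelian free group is large if it contains $\mathbb Z^2$. We remove the $\mathbb Z^2$ hypothesis and allow the base to be a free product of arbitrary finitely generated groups, subject to a non-degeneracy condition and a residual condition. In particular, every ascending HNN extension of a residually finite hyperbolic group with infinitely many ends is large. We also show that a group of positive deficiency which is an ascending HNN extension of any finitely generated group is large if and only if it has a non-metacyclic finite quotient. Finally, a residually finite group of positive deficiency that contains $\mathbb Z^2$ is large, unless it is the torus group or the Klein bottle group.

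## 1. Introduction

A group is *large* if a subgroup of finite index maps onto a non-abelian free group. It has *positive deficiency* if it has a finite presentation with more generators than relators. The *mapping torus* of an endomorphism $\phi$ of a group $H$ is
$$M(\phi)=\langle H,t\mid tht^{-1}=\phi(h),\ h\in H\rangle .$$
If $\phi$ is injective, this is an *ascending HNN extension* of $H$. We write $BS(1,m)=\langle a,t\mid tat^{-1}=a^m\rangle$ for $m\neq0$, and $\operatorname{Res}(G)$ for the intersection of the finite index subgroups of $G$.

### Previous results

Let $\phi$ be an injective endomorphism of a free group of finite rank at least 2.

* Button [B05, B08] proved that $M(\phi)$ is large if it contains $\mathbb Z^2$. He also proved this when $M(\phi)$ contains some $BS(1,m)$ and has virtual first Betti number at least 2.
* By work of Hagen–Wise [HW15, HW16] and Agol [A], $M(\phi)$ is large if $\phi$ is an automorphism (see [B13]). The same holds if $M(\phi)$ is hyperbolic and $\phi$ has an expanding irreducible train track representative.
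* A preprint of OpenAI [O, Theorem 1.2] shows that every hyperbolic $M(\phi)$ is virtually compact special, and hence large.
* Nyberg-Brodda [N] proved that $M(\phi)$ always virtually maps onto a non-elementary hyperbolic group.

Now let $G$ have a presentation of deficiency one.

* Button [B05, Theorem 5.5] proved that $G$ is large if one of the relators is a commutator and $G$ has a non-abelian finite quotient. He treated subgroup separable $G$ in [B10].
* Bieri [Bi] conjectured that if $G$ is an ascending HNN extension of a finitely generated group, then the base can be taken to be free. Kochloukova [K] proved this for automorphisms. Fisher and Linton [FL] proved it when $G$ satisfies the Atiyah conjecture.

### Results

**Theorem A.** *Let $H=A_1*\dots*A_k*F_r$ be finitely generated and not virtually cyclic, where $k,r\ge0$. Let $\phi$ be an injective endomorphism of $H$ that maps each $A_i$ into a conjugate of some $A_j$. Suppose that*

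*(i) no $\phi^n(H)$ is conjugate into any $A_i$, and*

*(ii) each non-trivial element of each $A_i$ survives in some finite quotient of $M(\phi)$.*

*Then $M(\phi)$ is large.*

For the Grushko decomposition of $H$, the condition on the groups $\phi(A_i)$ is automatic by Kurosh's theorem. Condition (ii) is automatic when $H$ is linear [BS, Theorem 1.6]. If (i) fails, then $M(\phi)$ is virtually an ascending HNN extension of a single $A_i$, and the free product plays no role.

**Corollary B.**

1. *Let $\phi$ be any endomorphism of $F_n$. If $\phi^n(F_n)$ is non-abelian, then $M(\phi)$ is large. Otherwise $M(\phi)$ is $\mathbb Z$ or some $BS(1,m)$.*
2. *Every ascending HNN extension of a residually finite hyperbolic group with infinitely many ends is large. In particular, $M(\phi)$ is large for every injective non-surjective endomorphism $\phi$ of a non-cyclic, torsion-free, residually finite hyperbolic group.*

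In the next theorem the base is only assumed to be finitely generated.

**Theorem C.** *Let $G$ have positive deficiency and be an ascending HNN extension of a finitely generated group. Then $G/\operatorname{Res}(G)$ is an ascending HNN extension of a finitely generated free group. Moreover, $G$ is large if and only if it has a finite quotient that is not metacyclic. If $G$ is residually finite, then $G$ is $\mathbb Z$, some $BS(1,m)$, or large.*

This proves Bieri's conjecture for residually finite groups.

**Theorem D.** *A residually finite group of positive deficiency that contains $\mathbb Z^2$ is large or isomorphic to $BS(1,\pm1)$.*

We also obtain the residually finite case of the conjectured Tits alternative for deficiency one, discussed in [B10, §3].

**Corollary E.** *A residually finite group of positive deficiency contains a non-abelian free group, unless it is $\mathbb Z$ or some $BS(1,m)$.*

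### What is new

Corollary B(1) is stated in neither [N] nor [O], but it can also be obtained by inserting [O, Theorem 1.2] into the proof of [N, Lemma 1.1]. Our proof uses neither preprint. That combination concerns virtually free bases only. To our knowledge, Theorem A for other bases, Corollary B(2), Theorems C and D, and Corollary E are new.

Theorem D replaces Button's commutator relator by an arbitrary $\mathbb Z^2$ subgroup, at the price of a stronger residual hypothesis. We do not settle whether every non-solvable residually finite group of deficiency one is large.

## 2. Preliminaries

### Mapping tori

**(M1)** If $q\colon H\to W$ is onto and $q\phi=\psi q$, then $M(\phi)$ maps onto $M(\psi)$, with kernel normally generated by the image of $\ker q$.

Now let $\phi$ be injective. Then $M(\phi)=K\rtimes\langle t\rangle$, where $K$ is the ascending union $\bigcup_{i\ge0}t^{-i}Ht^i$. This gives the next two facts.

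**(M2)** If $\theta(h)=a^{-1}\phi^n(h)a$ with $a\in H$ and $n\ge1$, then $M(\theta)\cong\langle H,a^{-1}t^n\rangle$ has index $n$ in $M(\phi)$.

**(M3)** If $\phi(H_0)\le H_0\le H$, then $M(\phi|_{H_0})\cong\langle H_0,t\rangle$ has index at most $[H:H_0]$ in $M(\phi)$. It equals $M(\phi)$ if $\phi(H)\le H_0$.

For finitely generated $H$, let $H(d)$ be the intersection of the subgroups of index at most $d$. It has finite index, and every homomorphism $H\to H'$ maps $H(d)$ into $H'(d)$.

Call a normal subgroup $N$ of finite index in $H$ *stable* if $\phi^{-1}(N)=N$. Then $\phi$ induces an automorphism of $H/N$. Finite intersections of stable subgroups are stable. The stable subgroups are exactly the intersections of $H$ with the kernels of finite quotients of $M(\phi)$.

### Quoted theorems

Let $F$ be free of finite rank at least 2, and let $\phi\colon F\to F$ be injective.

**(T1)** $M(\phi)$ is residually finite [BS, Theorem 1.2].

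**(T2)** If $M(\phi)$ contains $\mathbb Z^2$, then it is large [B05, Corollary 5.6].

**(T3)** If $\phi$ is an automorphism, then $M(\phi)$ is large. This combines (T2) with [Br], [HW15] and [A]; see [B13].

**(T4)** If $M(\phi)$ is not hyperbolic, then $\phi^i(w)=aw^da^{-1}$ for some $i\ge1$, $d\ne0$, $a\in F$ and $1\ne w\in F$ [M].

**(T5)** Suppose that a $\pi_1$-injective train track map of a finite graph has irreducible transition matrix, that every edge is expanding, and that its mapping torus has hyperbolic fundamental group. Then this group acts freely and cocompactly on a CAT(0) cube complex [HW16, Theorem B]. If it is non-elementary, it is therefore large [A, Corollary 1.2].

An immersion of a graph into itself that sends vertices to vertices is a $\pi_1$-injective train track map.

### Plain groups and free splittings

A *plain* group is a group $V=C_1*\dots*C_k*F_r$ with each $C_i$ finite and non-trivial. Put
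$$c(V)=k+2r.$$
This number depends only on $V$ and is additive under free products. It is at least 1 if $V\neq1$, and at least 2 if $V$ is infinite. Finitely generated subgroups of plain groups are plain.

We call $V$ *non-elementary* if it is not virtually cyclic. In that case some $V(d)$ is free and non-abelian. By (M3), statements (T1)–(T3) therefore hold with $V$ in place of $F$.

**Lemma 2.1.** *Let $\pi\colon V\to W$ be an epimorphism of plain groups that is injective on finite subgroups. Then $c(W)\le c(V)$, with equality only if $\pi$ is an isomorphism.*

*Proof.* Write $V=C_1*\dots*C_k*F_r$ and $W=D_1*\dots*D_l*F_s$. Each $\pi(C_i)$ is conjugate into some $D_{\sigma(i)}$. Let $m$ be the number of indices outside the image of $\sigma$, so that $l\le k+m$. Killing all the $D_{\sigma(i)}$ gives a quotient of $W$ generated by $r$ elements. Hence $m+s\le r$ by Grushko's theorem, and
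$$l+2s\le k+m+2s\le k+2r .$$

If equality holds, then $m=0$, $s=r$, and $\sigma$ is a bijection. Since $|C_i|\le|D_{\sigma(i)}|$, the rational Euler characteristics satisfy
$$\chi(V)=1-r-\sum_i\bigl(1-|C_i|^{-1}\bigr)\ge\chi(W).$$
Let $W_0\le W$ be free of finite index. Its preimage $V_0$ has the same index and is torsion-free, hence free. So $\operatorname{rank}V_0\le\operatorname{rank}W_0$. Free groups of finite rank are Hopfian, so the surjection $V_0\to W_0$ is injective. Hence $\pi$ is injective. ∎

A *free splitting* of a finitely generated group $H$ is an action on a simplicial tree $S$ without inversions, with trivial edge stabilisers and finitely many orbits of edges. It gives a decomposition $H=A_1*\dots*A_k*F_r$ in which the $A_i$ represent the non-trivial vertex stabilisers. Put $c(S)=k+2r$. If $H$ is plain and some $A_i$ is infinite, then $c(S)<c(H)$.

A *$\phi$-embedding* of $S$ is an injective continuous map $f\colon S\to S$ that sends vertices to vertices and satisfies $f(hx)=\phi(h)f(x)$.

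## 3. Making the vertex groups finite

The next proposition reduces Theorem A to plain groups, and it also drives the induction for plain groups. A related induction, over free products of cyclic groups, appears in [N].

**Proposition 3.1.** *Let $H$ be finitely generated and not virtually cyclic, let $\phi\colon H\to H$ be injective, and let $S$ be a free splitting of $H$. Assume that:*

*(a) $\phi$ maps each vertex stabiliser into a vertex stabiliser;*

*(b) no $\phi^n(H)$ fixes a vertex;*

*(c) each non-trivial element that fixes a vertex lies outside some stable subgroup.*

*Then there are a non-elementary plain group $W$ with $c(W)\le c(S)$, an injective endomorphism $\psi$ of $W$, and an epimorphism $q\colon H\to W$ with $q\phi=\psi q$. Moreover, every vertex stabiliser has finite image under $q$.*

*Proof.* Put $c=c(S)$. The group $\phi^c(H)\cong H$ fixes no vertex. It preserves no line and fixes no end, because edge stabilisers are trivial and it is not virtually cyclic. It therefore contains a free group $E$ of rank 2 that acts freely on $S$ [CM, Theorem 2.7]. Let $S_E$ be the minimal $E$-invariant subtree. The graph $S_E/E$ is finite.

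Consider the pairs $(e,e')$ of distinct oriented edges of $S_E$ with the same initial vertex. They form finitely many $E$-orbits. For each pair there is at most one $h\in H$ with $he=e'$, and such an $h$ is non-trivial and fixes a vertex. These elements lie in finitely many conjugacy classes. By (c), some stable subgroup $N$ contains none of them.

Let $R\le N$ be generated by the groups $N\cap H_v$, where $H_v$ runs over all vertex stabilisers. Then $R$ is normal in $H$, and
$$V=H/R\cong A_1/(N\cap A_1)*\dots*A_k/(N\cap A_k)*F_r$$
is plain, with $c(V)\le c$.

The quotient $S/R$ is a tree, since $R$ is generated by elements that fix vertices. By the choice of $N$, the map $S_E\to S/R$ is locally injective, and hence injective. As $E$ acts freely, $E\cap R=1$.

By (a), $\phi(R)\le R$, so $\phi$ induces an endomorphism $\bar\phi$ of $V$. If $a\in A_i$ and $\phi(a)\in R$, then $a\in\phi^{-1}(N)=N$, so $a\in R$. Thus $\bar\phi$ is injective on finite subgroups.

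Put $V_n=\bar\phi^n(V)$. By Lemma 2.1, at least one of the $c+1$ epimorphisms $V_n\to V_{n+1}$ with $0\le n\le c$ is injective. For this $n$ we have $V_c\le V_n$, so $\bar\phi$ is injective on $V_c$.

Take $W=V_c$, $\psi=\bar\phi|_W$ and $q(h)=\bar\phi^c(hR)$. Lemma 2.1 gives $c(W)\le c$. The group $W$ is the image of $\phi^c(H)$ in $V$, so it contains a copy of $E$ and is non-elementary. ∎

**Remark 3.2.** Hypotheses (a)–(c) hold if $H$ is a non-elementary plain group that fixes no vertex and $S$ has a $\phi$-embedding $f$. Indeed, (a) follows from equivariance and (c) from (T1). For (b), note that $f^n$ maps the axis of a hyperbolic element $h$ onto a line along which $\phi^n(h)$ translates.

**Lemma 3.3.** *Let $\phi$ be an injective endomorphism of a non-elementary plain group $V$. Let $S$ be a free splitting in which $V$ fixes no vertex. If $S$ has a $\phi$-embedding $f$ that sends each edge to a single edge, then $M(\phi)$ is large.*

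*Proof.* Take $q,W,\psi$ from Proposition 3.1. Choose $g\in V$ such that $q(g)$ has infinite order, and fix a vertex $x$. Since $f$ is an isometric embedding,
$$d\bigl(f^n(x),\phi^n(g)f^n(x)\bigr)=d(x,gx)\quad\text{for all }n.$$
The action is cocompact, so there is a constant $\rho$ such that every $\phi^n(g)$ has a conjugate in $\Omega=\{h: d(x,hx)\le\rho\}$.

The group $W$ acts on the graph $S/\ker q$ with finite vertex stabilisers and finitely many orbits of edges. This graph is therefore locally finite, and $q(\Omega)$ is finite. Hence $\psi^m(q(g))$ and $\psi^n(q(g))$ are conjugate in $W$ for some $m<n$.

Put $u=\psi^m(q(g))$. It has infinite order, and $\psi^{n-m}(u)=aua^{-1}$ for some $a\in W$. So $u$ and $a^{-1}t^{n-m}$ generate $\mathbb Z^2$ in $M(\psi)$. Now apply (T2) and (M1). ∎

**Lemma 3.4.** *Let a free group $F$ of finite rank at least 2 act freely and minimally on a tree $S$. Let $\theta\colon F\to F$ be injective and let $h$ be a $\theta$-embedding of $S$. Let $\mathcal Y$ be an $F$-invariant family of at least two subtrees, each containing an edge, such that every edge lies in exactly one member. Suppose there is an injection $\eta\colon\mathcal Y\to\mathcal Y$ with $h(Y)\subseteq\eta(Y)$ for all $Y$. Then $M(\theta)$ is large.*

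*Proof.* Replace each $Y\in\mathcal Y$ by the cone on its vertex set. The result is a tree $\Sigma$, essentially Guirardel's skeleton of a transverse covering [G]. Its vertices are the vertices of $S$ and the members of $\mathcal Y$. Its edges are the pairs $(x,Y)$ with $x\in Y$.

Since $F$ acts freely on $S$ with finite quotient, $\Sigma$ is a free splitting. By minimality of $S$, the group $F$ fixes no vertex of $\Sigma$. The map $\eta$ is determined by $h$, so it is $\theta$-equivariant. Together, $h$ and $\eta$ define a $\theta$-embedding of $\Sigma$ that sends edges to edges. Apply Lemma 3.3. ∎

## 4. An invariant tree

The following is a version for plain groups of the expanding immersions of Reynolds [R] and Mutanguha [M]. The idea of separating long edges from short ones comes from their work. We give a direct proof.

**Proposition 4.1.** *Let $\phi$ be an injective, non-surjective endomorphism of a non-elementary plain group $V$. Then $V$ acts minimally on a tree $S$ that is not a point, with finitely many orbits of edges and trivial stabilisers of oriented edges, such that one of the following holds.*

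1. *$\phi(V)$ fixes a vertex.*
2. *$S$ has a $\phi$-embedding $f$, linear on edges, with the following property:*
$$\text{for all edges }P,Q\text{ there are }j\ge0\text{ and }v\in V\text{ with }vQ\subseteq f^j(P).\tag{$*$}$$

The action may invert edges, but its barycentric subdivision $S'$ is a free splitting. In case 2, $f$ is also a $\phi$-embedding of $S'$.

*Proof.* Write $V=C_1*\dots*C_k*F_r$. Fix a minimal free splitting $T$ with finite vertex stabilisers. It is locally finite, and its space of ends $X$ is a Cantor set.

Let $T_n$ be the minimal $\phi^n(V)$-invariant subtree of $T$. We let $V$ act on $T_n$ through $\phi^n$. This action is proper and cocompact. In particular, $\phi$ induces a quasi-isometric embedding $T\to T$, and hence a continuous injection $\Phi\colon X\to X$ with $\Phi(vx)=\phi(v)\Phi(x)$. The map $\Phi^n$ identifies $X$ equivariantly with the space of ends of $T_n$.

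A *cut* is a partition of $X$ into two non-empty clopen sets. Through $\Phi^n$, each edge of $T_n$ determines a cut. Let $\ell_n(P)$ be the number of edges of $T_n$ that determine the cut $P$. The function $\ell_n$ is $V$-invariant. If $\ell_n(P)>0$, the edges determining $P$ form one *natural edge* of $T_n$, that is, a maximal segment whose interior vertices have valence 2.

For a cut $Q=\{X_1,X_2\}$, put $\Phi^*Q=\{\Phi^{-1}X_1,\Phi^{-1}X_2\}$. This is a cut unless one part is empty. We have $\Phi^*(\phi(v)Q)=v\,\Phi^*Q$. For a set $\mathcal L$ of cuts, let $\Phi^*\mathcal L$ be the set of those $\Phi^*Q$, with $Q\in\mathcal L$, that are cuts.

*Step 1: $T_n$ has at most $b=3(k+r)$ orbits of natural edges.*

The quotient graph of groups has first Betti number $r$ and exactly $k$ vertices with non-trivial group. By minimality, the other vertices have valence at least 2. Erasing those other vertices that have valence 2 leaves a graph with at most $3(k+r)$ edges.

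*Step 2: the numbers $\ell_n(P)$ are unbounded.*

Otherwise the graphs $T_n/\phi^n(V)$ have bounded size. Each $\phi^n(V)$ is then generated by elements that move some vertex of $T$ a uniformly bounded distance. Since $V$ acts properly and cocompactly on $T$, these subgroups fall into finitely many conjugacy classes.

So some $\phi^m(V)$ is conjugate to its proper subgroup $\phi^n(V)$, where $n>m$. The two subgroups then have the same image in every finite quotient of $V$. This contradicts M. Hall's theorem that finitely generated subgroups of virtually free groups are separable.

*Step 3: there is $\kappa\ge1$ such that, for every $n$ and all cuts $P,Q$ with $P=\Phi^*Q$,*
$$\ell_n(Q)\le\ell_{n+1}(P)\le\kappa\,\ell_n(P)+\kappa.$$

An edge that determines $Q$ in $T_n$ lies in $T_{n+1}$ and determines $P$ there. This gives the first inequality.

Write $P=\{X_1,X_2\}$. Then $\ell_n(P)$ is the distance in $T$ between the convex hulls of the infinite sets $\Phi^nX_1$ and $\Phi^nX_2$. By stability of quasi-geodesics, the quasi-isometric embedding $T\to T$ maps the hull of $\Phi^nX_i$ into a uniformly bounded neighbourhood of the hull of $\Phi^{n+1}X_i$. This gives the second inequality.

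*Step 4: an invariant set of cuts.*

Fix $n$ such that $\ell_n$ takes a value greater than $(2\kappa)^{b+1}$. By Step 1, it takes at most $b$ non-zero values. So for some $a=(2\kappa)^j$ with $0\le j\le b$, it takes no value in $(a,2\kappa a]$. The set
$$\mathcal L_0=\{P:\ell_n(P)>a\}=\{P:\ell_n(P)>2\kappa a\}$$
is non-empty and consists of finitely many $V$-orbits.

If $Q\in\mathcal L_0$ and $P=\Phi^*Q$ is a cut, Step 3 gives $\ell_n(P)>2a-1\ge a$. Thus $\Phi^*\mathcal L_0\subseteq\mathcal L_0$.

Choose a minimal non-empty $V$-invariant set $\mathcal L\subseteq\mathcal L_0$ with $\Phi^*\mathcal L\subseteq\mathcal L$. The set $\Phi^*\mathcal L$ is again $V$-invariant and closed under $\Phi^*$. So it is empty or equal to $\mathcal L$.

*Step 5: the tree and the map.*

Regard the natural edges of $T_n$ as single edges, and collapse those whose cuts are not in $\mathcal L$. This gives a minimal $V$-tree $S$ with edge set $\mathcal L$ and trivial stabilisers of oriented edges.

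For a triple $\xi$ of distinct points of $X$, let $m(\xi)\in S$ be the image of the centre of the tripod in $T_n$ with ends $\Phi^n\xi$. Every vertex of $S$ has this form. The vertex $m(\xi)$ lies on the side of an edge $Q$ that contains at least two points of $\xi$. Therefore, for $Q\in\mathcal L$:

> $Q$ separates $m(\Phi\xi)$ from $m(\Phi\xi')$ if and only if $\Phi^*Q$ is an edge of $S$ that separates $m(\xi)$ from $m(\xi')$.

It follows that $f(m(\xi))=m(\Phi\xi)$ is a well-defined $\phi$-equivariant map on vertices. If $\Phi^*\mathcal L$ is empty, then $f$ is constant and case 1 holds.

Suppose that $\Phi^*\mathcal L=\mathcal L$, and extend $f$ linearly over the edges. The segment $f(P)$ consists of exactly the edges $Q$ with $\Phi^*Q=P$. These segments are non-degenerate, and no two of them share an edge. So $f$ is locally injective, and hence injective.

Finally, minimality of $\mathcal L$ gives $\bigcup_{j\ge0}(\Phi^*)^j(VQ)=\mathcal L$ for every $Q\in\mathcal L$. This is $(*)$. ∎

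## 5. Mapping tori of plain groups

**Theorem 5.1.** *If $\phi$ is an injective endomorphism of a non-elementary plain group $V$, then $M(\phi)$ is large.*

*Proof.* We use induction on $c(V)$. By (T3), we may assume that $\phi$ is not surjective. Take $S$ from Proposition 4.1.

*Step 1: reductions.*

Suppose that $\phi(V)$ fixes a vertex. The stabiliser $A$ of that vertex is a proper free factor of $V$ containing $\phi(V)$. So $A$ is non-elementary and plain, and $c(A)<c(V)$. By (M3), $M(\phi)\cong M(\phi|_A)$, which is large by induction.

We may therefore assume that there is a $\phi$-embedding $f$ satisfying $(*)$. If some vertex stabiliser is infinite, then $c(S')<c(V)$. In that case Remark 3.2, Proposition 3.1, induction and (M1) finish the proof. If $f$ sends every edge to a single edge, Lemma 3.3 applies to $S'$.

So assume that vertex stabilisers are finite and that some edge has an image of length at least 2. By $(*)$, and because there are finitely many orbits of edges, some power of $f$ sends every edge to a path of length at least 2. Hence the length of $f^n(P)$ tends to infinity for every edge $P$.

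The group $V$ has finitely many conjugacy classes of torsion elements. By (T1), it therefore has a torsion-free stable subgroup $F$. This is a non-abelian free group acting freely and minimally on $S$. The map $f$ induces an immersion $\bar f$ of the finite graph $\Gamma=S/F$ into itself, representing $\phi|_F$.

*Step 2: if $i\ge1$ and $\bar f^i(e)$ crosses the edge $e'$, then $\bar f^{\,l}(e')$ crosses $e$ for some multiple $l\ge0$ of $i$.*

Choose lifts $P,P'$ of $e,e'$ with $P'\subseteq f^i(P)$. By $(*)$, we have $vP\subseteq f^j(P')$ for some $j\geq0$ and $v\in V$. Put $d=i+j$, and define $\tau\colon V\to V$ by $\tau(x)=\phi^d(x)v$. Then $\tau(x)P\subseteq f^d(xP)$ for all $x\in V$.

Since $F$ is stable, $\tau$ induces a permutation of the finite set $V/F$. So $\tau^s(1)\in F$ for some positive multiple $s$ of $i$. We have
$$\tau^s(1)P\subseteq f^{d(s-1)}(vP)\subseteq f^{ds-i}(P'),$$
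so $l=ds-i$ works.

*Step 3: the case where some power of $\bar f$ has reducible transition matrix.*

Let $\bar f^i$ be such a power. By Step 2, the relation "some iterate of $\bar f^i$ maps $e$ across $e'$" is an equivalence relation on the edges of $\Gamma$. It has at least two classes, which we call colours. Lift the colouring to $S$. The map $h=f^i$ sends each edge to a path of the same colour.

Let $\mathcal Y$ be the family of maximal monochromatic subtrees. Each $h(Y)$ lies in a unique $\eta(Y)\in\mathcal Y$. Suppose that $\eta(Y)=\eta(Y')$. Take a segment $J$ whose first edge is in $Y$ and whose last edge is in $Y'$. The segment $h(J)$ begins and ends in $\eta(Y)$, so it is monochromatic. Hence $J$ is monochromatic and $Y=Y'$.

Lemma 3.4 shows that $M(\phi^i|_F)$ is large. By (M2) and (M3), so is $M(\phi)$.

*Step 4: the case where every power of $\bar f$ has irreducible transition matrix.*

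If $M(\phi|_F)$ is hyperbolic, apply (T5) to a power of $\bar f$ that fixes a vertex.

Otherwise (T4) gives $\phi^i(w)=aw^da^{-1}$ with $a,w\in F$ and $w\neq1$. Put $\theta(x)=a^{-1}\phi^i(x)a$ for $x\in F$, and put $h=a^{-1}f^i$. Then $h$ is a $\theta$-embedding that covers $\bar f^i$.

Let $L$ be the axis of $w$. The line $h(L)$ is invariant under $\theta(w)=w^d$, so $h(L)=L$. Thus $h(uL)=\theta(u)L$ for $u\in F$. As $h$ is injective, it induces an injection of $\mathcal Y=\{uL:u\in F\}$ into itself.

The image of $L$ in $\Gamma$ is invariant under $\bar f^i$, so it is all of $\Gamma$. Hence $\mathcal Y$ covers $S$. In particular, it has at least two members.

Distinct members of $\mathcal Y$ have uniformly bounded overlap. Indeed, let $p$ be the translation length of $w$, and suppose that $L\cap uL$ has more than $p^2$ edges. Then two of these edges lie both in one $\langle w\rangle$-orbit and in one $\langle uwu^{-1}\rangle$-orbit. Since the action is free, $w$ and $uwu^{-1}$ have a common non-trivial power, so $uL=L$.

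If two distinct members shared an edge, their images under $h^n$ would be distinct members with arbitrarily long overlap. So every edge lies in exactly one member. By Lemma 3.4, $M(\theta)$ is large, and hence so is $M(\phi)$. ∎

## 6. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* The Bass–Serre tree of the given free product satisfies the hypotheses of Proposition 3.1. By (M1), $M(\phi)$ maps onto an ascending HNN extension of a non-elementary plain group. That group is large by Theorem 5.1. ∎

*Proof of Corollary B(1).* The ranks of the groups $\phi^j(F_n)$ are non-increasing, so $\phi^j(F_n)$ and $\phi^{j+1}(F_n)$ have the same rank for some $j\le n$. By the Hopf property, $\phi$ is injective on $\phi^j(F_n)$, and hence on $F=\phi^n(F_n)$. The subgroup $\ker\phi^n$ dies in $M(\phi)$, so (M1) gives $M(\phi)\cong M(\phi|_F)$.

If $F$ is non-abelian, apply Theorem 5.1. If $F$ has rank 0 or 1, the mapping torus is $\mathbb Z$ or $BS(1,m)$ respectively. ∎

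*Proof of Corollary B(2).* Let $\phi$ be an injective endomorphism of a residually finite hyperbolic group $H$ with infinitely many ends. Hyperbolic groups have finitely many conjugacy classes of torsion elements, so some $H(d)$ is torsion-free. By (M3), we may assume that $H$ is torsion-free.

Let $H=A_1*\dots*A_k*F_r$ be the Grushko decomposition. Each $A_i$ is a one-ended torsion-free hyperbolic group, so $A_i\neq H$. By Sela's theorem [Se], every injective endomorphism of such a group is onto. We check the hypotheses of Theorem A.

(i) If $\phi^n(H)$ were conjugate into $A_i$, there would be an injection $H\to A_i$. Its restriction to $A_i$ would already be onto, forcing $H=A_i$.

(ii) Let $1\ne x\in A_i$. Since there are finitely many factors, we can find $j$, $m\ge0$, $n\ge1$ and $a\in H$ with two properties:

* $\phi^m(x)$ is conjugate to an element $y\in A_j$;
* $\theta=a^{-1}\phi^n(\cdot)a$ maps $A_j$ into itself.

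Then $\theta|_{A_j}$ is an automorphism. Choose $d$ with $y\notin A_j(d)$. As $A_j$ is a retract of $H$, we have $H(d)\cap A_j=A_j(d)$. Hence $\theta^s(y)\notin H(d)$ for all $s\geq 0$, and so $\phi^{m+ns}(x)\notin H(d)$.

Since $\phi(H(d))\le H(d)$, no $\phi^l(x)$ lies in $H(d)$. The ascending union $\bigcup_{l\geq0}\phi^{-l}(H(d))$ is thus a stable subgroup that does not contain $x$.

Theorem A now applies. For the last assertion of the corollary, Sela's theorem shows that the base group is not one-ended, so it has infinitely many ends. ∎

## 7. Ascending HNN extensions of positive deficiency

Write $I_B$ for the augmentation ideal of $\mathbb ZB$, viewed as a left module. For a right module $U$ we have $H_2(B;U)\cong\operatorname{Tor}_1^{\mathbb ZB}(U,I_B)$. So $I_B$ is flat if and only if $B$ has homological dimension at most one. By Shapiro's lemma, this property passes to subgroups.

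The first step is a Novikov ring argument of the kind used by Kochloukova [K] and Bieri [Bi].

**Lemma 7.1.** *Let $\phi$ be an injective endomorphism of a finitely generated group $B$. If $G=M(\phi)$ has positive deficiency, then $I_B$ is flat.*

*Proof.* Write $G=K\rtimes\langle t\rangle$ and $R=\mathbb ZG$. Let $\widehat R\supseteq R$ be the Novikov ring of series $\sum_{j\le j_0}c_jt^j$ with $c_j\in\mathbb ZK$. The main theorem of [K] states that a square matrix over $\widehat R$ with a one-sided inverse is invertible.

The $R$-module $I_G/R(t-1)$ is isomorphic to $I_K$, with $K$ acting by left multiplication and $t$ by conjugation. After adding trivial relators if necessary, $G$ has a presentation with $n$ generators and $n-1$ relators. Fox calculus gives a presentation of $I_G$ of the same size. Killing $t-1$ adds one relation, so there is an exact sequence
$$R^n\xrightarrow{\ \cdot J\ }R^n\longrightarrow I_K\longrightarrow0,\tag{1}$$
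where $J$ is a square matrix acting on row vectors.

Let $b_1,\dots,b_m$ generate $B$. The elements $b_i-1$ generate $I_K$ over $R$, and
$$t\cdot(b_i-1)=\phi(b_i)-1=\sum_j a_{ij}(b_j-1)$$
for some matrix $A=(a_{ij})$ over $\mathbb ZB$. The matrix $1-t^{-1}A$ is invertible over $\widehat R$ by the geometric series. Hence $\widehat R\otimes_RI_K=0$. By (1), $J$ has a left inverse over $\widehat R$, so it is invertible over $\widehat R$.

Let $U$ be a right $\mathbb ZK$-module. Then $U\otimes_{\mathbb ZK}R=\bigoplus_jUt^j$ embeds in the right $\widehat R$-module of series $\sum_{j\le j_0}u_jt^j$. So multiplication by $J$ is injective on $(U\otimes_{\mathbb ZK}R)^n$.

Taking $U=\mathbb ZK$ shows that (1) is a free resolution of $I_K$ over $\mathbb ZK$. Taking $U$ arbitrary then gives $\operatorname{Tor}_1^{\mathbb ZK}(U,I_K)=0$. Thus $I_K$ is flat, and hence so is $I_B$. ∎

Finitely generated groups of homological dimension one are known to be free if they satisfy the Atiyah conjecture [KLL], or if they are residually finite $p$-groups [E]. The next proposition extends this to all residually finite groups. The passage from flat to projective is in the spirit of Jøndrup [J].

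**Proposition 7.2.** *If $B$ is finitely generated and $I_B$ is flat, then $B/\operatorname{Res}(B)$ is free.*

*Proof.* Fix a prime $p$. Let $N$ be any normal subgroup of finite index in $B$. Let $\mathcal N$ be the set of normal subgroups of $B$ that lie in $N$ with index a power of $p$. This set is closed under finite intersections. Put
$$D_N=\bigcap\mathcal N,\qquad Q=B/D_N,\qquad \Lambda=\mathbb ZQ,\qquad P=\Lambda\otimes_{\mathbb ZB}I_B .$$
Then $P$ is a finitely generated flat $\Lambda$-module.

Let $\Lambda_\alpha$ run over the finite rings $(\mathbb Z/p^j)[B/N']$ with $j\ge1$ and $N'\in\mathcal N$. The ring $\Lambda$ embeds in $\prod_\alpha\Lambda_\alpha$. Each $\Lambda_\alpha$ maps onto $\Lambda_0=\mathbb F_p[B/N]$. The kernel of this map is nilpotent, because $N/N'$ is a normal $p$-subgroup of $B/N'$.

*Step 1: $P$ is projective.*

Take an exact sequence $0\to Y\to\Lambda^m\to P\to0$. By flatness, $\Lambda_0\otimes_\Lambda Y$ embeds in $\Lambda_0^m$, so it is finite. Choose $y_1,\dots,y_s\in Y$ whose images generate it. Since the kernels above are nilpotent, the images of the $y_i$ generate $\Lambda_\alpha\otimes_\Lambda Y$ for every $\alpha$.

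By Villamayor's criterion for flatness [L, Theorem 4.23], there is a homomorphism $\rho\colon\Lambda^m\to Y$ that fixes $y_1,\dots,y_s$. The induced endomorphism of $\Lambda_\alpha^m$ then fixes the whole image of $Y$. So for each $y\in Y$, the element $\rho(y)-y$ vanishes in every $\Lambda_\alpha^m$, and hence is zero. Thus $\rho$ is a retraction onto $Y$, and $P$ is projective.

*Step 2: $Q$ is free.*

The kernel of the natural surjection $P\to I_Q$ is generated by the elements $1\otimes(x-1)$ with $x\in D_N$. For $\Lambda_\alpha=(\mathbb Z/p^j)[B/N']$, the map
$$N'\to\Lambda_\alpha\otimes_\Lambda P,\qquad x\mapsto1\otimes(x-1)$$
is a homomorphism to an abelian group of exponent dividing $p^j$. It therefore kills $[N',N'](N')^{p^j}$. This subgroup belongs to $\mathcal N$, so it contains $D_N$.

Being projective, $P$ embeds in $\prod_\alpha\Lambda_\alpha\otimes_\Lambda P$. So the generators of the kernel vanish, and $I_Q\cong P$ is projective. Thus $Q$ is finitely generated and has cohomological dimension at most one. It is free by Stallings' theorem [St].

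*Step 3: conclusion.*

Free groups are residually finite $p$-groups, and $D_B$ lies in the kernel of every homomorphism from $B$ to a finite $p$-group. Step 2 therefore gives $D_B\le D_N\le N$ for every $N$. Hence $D_B=\operatorname{Res}(B)$. Step 2 with $N=B$ shows that $B/D_B$ is free. ∎

*Proof of Theorem C.* Write $G=M(\phi)$ with finitely generated base $B$. By Lemma 7.1 and Proposition 7.2, $\bar B=B/\operatorname{Res}(B)$ is free of finite rank. The subgroup $\operatorname{Res}(B)$ is invariant under all endomorphisms, so $\phi$ induces an endomorphism $\bar\phi$ of $\bar B$.

By (M1), $G$ maps onto $M(\bar\phi)$ with kernel normally generated by $\operatorname{Res}(B)$. This kernel lies in $\operatorname{Res}(G)$. By the proof of Corollary B(1), $M(\bar\phi)$ is an ascending HNN extension of a finitely generated free group, so it is residually finite [BS]. Hence $G/\operatorname{Res}(G)\cong M(\bar\phi)$.

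By Corollary B(1), this quotient is large, $\mathbb Z$, or some $BS(1,m)$. In the first case $G$ is large. In the other cases every finite quotient of $G$ is metacyclic. Conversely, a large group has a non-solvable finite quotient. ∎

*Proof of Corollary E.* A group of positive deficiency maps onto $\mathbb Z$. Bieri and Strebel [BiS] proved that a finitely presented group which maps onto $\mathbb Z$ and has no non-abelian free subgroup is an ascending HNN extension of a finitely generated group. Such a group is not large, so Theorem C gives the result. ∎

## 8. Proof of Theorem D

We use Howie's criterion [H], in the form given in [B05, Corollary 2.4]: a finitely presented group is large if it has an epimorphism to $\mathbb Z$ whose kernel has infinite first Betti number. Recall that a subgroup is *separable* if it is an intersection of subgroups of finite index.

**Lemma 8.1.** *Let $C$ be a finite connected 2-complex with $\chi(C)\le0$, and let $G=\pi_1C$. Let $A\le G$ be a separable subgroup of infinite index with $b_1(A)<\infty$. If the corresponding cover $C_A$ has $H_2(C_A;\mathbb Q)\ne0$, then $G$ is large.*

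*Proof.* Let $z\neq0$ be a cellular 2-cycle in $C_A$, supported on $s$ cells. Choose a strictly decreasing sequence $G_1>G_2>\cdots$ of finite index subgroups with intersection $A$, and let $C_i$ be the corresponding covers. After discarding initial terms, we may assume that the $s$ cells have distinct images in every $C_i$. Let $z_i$ be the image of $z$ in $C_i$.

Fix $n>b_1(A)$. For $i\le n$, let $w_i$ be the transfer of $z_i$ to $C_n$. Its support is the full preimage of the support of $z_i$, and has $s[G_i:G_n]$ cells. The supports of $w_1,\dots,w_n$ are therefore non-empty and strictly nested, so these cycles are linearly independent. There are no 3-cells, so $b_2(C_n)\ge n$. Hence
$$b_1(C_n)=1+b_2(C_n)-\chi(C_n)>b_1(A).$$

So some epimorphism $G_n\to\mathbb Z$ vanishes on $A$. The corresponding infinite cyclic cover $C'$ of $C_n$ is covered by $C_A$. The image of $z$ in $C'$ is a non-zero cycle, because it maps to $z_n$.

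The rational chain complex of $C'$ consists of finitely generated free $\mathbb Q[u^{\pm1}]$-modules. After tensoring with $\mathbb Q(u)$, it has non-zero second homology and Euler characteristic $\chi(C_n)\le0$. Its first homology is therefore non-zero. Thus $H_1(C';\mathbb Q)$ is infinite-dimensional, and Howie's criterion applies to $G_n$. ∎

*Proof of Theorem D.* Let $C$ be the complex of a presentation of $G$ with more generators than relators, so that $\chi(C)\le0$. Suppose that $G$ is not large.

The trivial subgroup is separable. By Lemma 8.1, the universal cover of $C$ therefore has no non-zero 2-cycle. So $C$ is aspherical, and $G$ is torsion-free and does not contain $\mathbb Z^3$.

Let $A$ be a maximal abelian subgroup containing the given $\mathbb Z^2$. It is torsion-free of rank 2. Hence $b_1(A)=2$ and $H_2(C_A;\mathbb Q)=H_2(A;\mathbb Q)=\mathbb Q$.

As $G$ is residually finite, the closure of $A$ in the profinite topology of $G$ is abelian. By maximality, $A$ is separable. Lemma 8.1 now forces $A$ to have finite index. So $G$ is torsion-free and virtually $\mathbb Z^2$, which means that $G\cong BS(1,\pm1)$. ∎
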